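\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mf{g}}
\newcommand{\h}{\mf{h}}
\newcommand{\n}{\mf{n}}
\newcommand{\p}{\mf{p}}
\newcommand{\lev}{\mf{l}}
\newcommand{\cc}{\mf{c}}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\affg}{\widehat{\g}}
\newcommand{\vac}{|0\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Slo}{\mathscr{S}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ind}{Ind}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
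\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\title{Associated varieties of simple affine vertex superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple affine vertex superalgebra of a basic classical Lie superalgebra has an irreducible associated variety at every noncritical level. Furthermore, we show that this variety is parabolically induced from a nilpotent orbit and the characters of a Levi subalgebra.
\end{abstract}

\maketitle

\section{Introduction}
A vertex superalgebra $V$ has a supercommutative quotient $R_V=V/C_2(V)$, introduced by Zhu \cite{Zhu}, which generates the graded algebra of the canonical filtration of $V$ \cite{Li}. The maximal spectrum $X_V$ of $R_V$ is the {\em associated variety} of $V$ \cite{A12}. For the simple affine vertex superalgebra $L_k(\g)$, it is a closed cone in $\g_\ev^*$, stable under a connected group $G$ with Lie algebra $\g_\ev$.

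Unlike the associated variety of a primitive ideal, $X_{L_k(\g)}$ need not consist of nilpotent elements. Arakawa and Moreau found sheet closures among these varieties, and conjectured that $X_{L_k(\g)}$ is always equidimensional \cite[Conjecture 1]{AM}. For simply-laced Lie algebras, Shan, Yan and Zhao \cite{SYZ} predicted an explicit irreducible variety. Their prediction was recently confirmed in type $A$ by Jin \cite{Jin}. Adamovi\'c, Dai and Sun \cite{ADS} found, for every simple Lie algebra, the levels at which $X_{L_k(\g)}$ lies in the nilpotent cone, that is, at which $L_k(\g)$ is {\em quasi-lisse}. For Lie superalgebras the known results concern particular families (see e.g.\ \cite{HLi,FS}), and we are not aware of any statement valid at all noncritical levels.

The first aim of this paper is to settle the equidimensionality problem for affine vertex superalgebras. Let $\h$ be a Cartan subalgebra of $\g$. By a {\em Levi subalgebra} we mean the stabilizer $\lev=\g^\lam$ in $\g$ of some $\lam\in\h^*$. We write $\cc(\lev)\subset\h^*$ for the space of characters of $\lev$.

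\begin{Th}\label{Th:main}
Let $\g$ be a basic classical simple Lie superalgebra, and let $k\neq -h^\vee$ be a complex number. Then $X_{L_k(\g)}$ is irreducible. More precisely, there are a Levi subalgebra $\lev$ of $\g$ and a nilpotent orbit $\OO\subset\lev_\ev^*$ such that
$$X_{L_k(\g)}=\overline{G.(\cc(\lev)+\OO)}.$$
\end{Th}

The theorem covers $\mf{sl}(m|n)$ with $m\ne n$, $\mf{psl}(n|n)$, $\mf{osp}(m|2n)$, $F(4)$, $G(3)$ and $D(2,1;a)$ for every value of $a$. The proof also applies when $\g_\od=0$. In the super case the odd roots of $\lev$ may cut $\cc(\lev)$ down to a proper subspace of the characters of $\lev_\ev$. The sets $G.(\cc(\lev)+\OO)$ are therefore more general than those attached to the Jordan classes of $\g_\ev$.

\begin{Co}\label{Co:main}
In the notation of Theorem \ref{Th:main}, set $X=X_{L_k(\g)}$.
\begin{enumerate}
\item The nilpotent elements of $X$ form the closure of the induced orbit $\Ind_{\lev_\ev}^{\g_\ev}(\OO)$, and $\dim X=\dim\Ind_{\lev_\ev}^{\g_\ev}(\OO)+\dim\cc(\lev)$.
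\item For every nilpotent $f\in X$, the intersection of $X$ with the Slodowy slice $\Slo_f\subset\g_\ev^*$ is equidimensional, of dimension $\dim X-\dim G.f$.
\end{enumerate}
\end{Co}

The second aim is a reduction principle. If $X_{L_k(\g)}$ contains an integral weight $\nu$, then the {\em whole} of $X_{L_k(\g)}$ is induced from the associated variety of the simple affine vertex superalgebra of $\g^\nu$ (Theorem \ref{Th:Levi}). One inclusion comes from a Wakimoto realization, and for Lie algebras it goes back to \cite{ADS}. For the opposite inclusion we construct ordinary modules whose highest weights tend to infinity, and we use the fact that each of them is supported on all of $X_{L_k(\g)}$ (Theorem \ref{Th:support}).

When no reduction is possible, we attach to two points of the variety a system of differential equations on a compact Lie group, depending on a parameter $q$. The simplicity of $L_k(\g)$ provides a formal solution at $q=0$. The system is elliptic, so it has a solution for every $q$, and irreducibility follows by letting $q$ tend to infinity (Theorem \ref{Th:elliptic}).

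These arguments use neither explicit singular vectors nor character formulas for $L_k(\g)$. On the other hand, they do not give the pair $(\lev,\OO)$ as a function of $k$. We make no claim about the critical level, or about vertex algebras that are not affine.

\section{Affine vertex superalgebras and Levi subalgebras}\label{sec:setup}
We work over $\C$, with the usual sign rule. We need a class of Lie superalgebras which is stable under passing to Levi subalgebras.

\subsection{Notations}
Let $\kappa_\g$ denote the Killing form of a finite-dimensional Lie superalgebra $\g$.

\begin{Def}
A {\em datum} $(\g,\kappa,G)$ consists of a finite-dimensional Lie superalgebra $\g$, an even supersymmetric invariant form $\kappa$ on $\g$, and a connected reductive group $G$ with Lie algebra $\g_\ev$, such that:
\begin{enumerate}
\item the adjoint action of $\g_\ev$ on $\g$ integrates to $G$;
\item the Lie algebra $\h$ of a maximal torus $T\subset G$ is its own centralizer in $\g$;
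\item the form $B=\kappa+\frac12\kappa_\g$ is nondegenerate.
\end{enumerate}
\end{Def}

Let $\Lambda\subset\h^*$ be the character lattice of $T$, and $\h_\R^*$ its real span. We view $\h^*$ as the space of linear forms on $\g$ that vanish on all root spaces. For a root $\alpha$, define $h_\alpha\in\h$ by $B(h_\alpha,\cdot)=\alpha$. Then $[a,b]=B(a,b)h_\alpha$ for $a\in\g_\alpha$, $b\in\g_{-\alpha}$. The datum is called {\em rational} if every $h_\alpha$ is proportional to a cocharacter of $T$.

A basic classical simple Lie superalgebra with $\kappa=k(~|~)$ and $k\neq-h^\vee$ gives a datum, with $B=(k+h^\vee)(~|~)$. By the description of the root systems in \cite{Kac}, this datum is rational unless $\g=D(2,1;a)$ with $a\notin\Q$.

Set $\g'=[\g,\g]$ and, for $\lam\in\h^*$,
$$\g^\lam=\h\oplus\bigoplus_{\lam(h_\alpha)=0}\g_\alpha,\qquad
\cc(\g)=(\g')^\perp=\{\lam\in\h^*\mid\g^\lam=\g\}.$$
Let $\lev=\g^\lam$. It is the centralizer of an element of $\h$, hence also of a cocharacter $\eta$ of $T$. The signs of the $\eta$-degrees give a decomposition $\g=\n_-\oplus\lev\oplus\n$, and we set $\p=\lev\oplus\n$. We identify $\lev^*$ with the annihilator of $\n_-\oplus\n$. Let $L\subset G$ be the Levi subgroup with Lie algebra $\lev_\ev$, and put
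$$\kappa'=B|_\lev-\tfrac12\kappa_\lev.$$
Then $(\lev,\kappa',L)$ is a datum with the same elements $h_\alpha$. It is rational if $(\g,\kappa,G)$ is.

\subsection{Associated varieties}
Let $\affg$ be the affinization of $\g$. We write $a(n)=a\otimes t^n$ and always let the central element act as $1$, so that
$$[a(m),b(n)]=[a,b](m+n)+m\kappa(a,b)\delta_{m+n,0}.$$
Let $V^\kappa(\g)$ be the universal affine vertex superalgebra and $\mc{I}_\g$ its maximal proper graded ideal. Set
$$V=L_\kappa(\g)=V^\kappa(\g)/\mc{I}_\g.$$
The Sugawara construction with respect to $B$ makes $V$ conformal. The contragredient of $V$ is a simple $\affg$-module with trivial top component, so it is isomorphic to $V$. Thus $V$ carries a nondegenerate invariant bilinear form.

Let $\sigma\colon V^\kappa(\g)\to R_{V^\kappa(\g)}=S(\g)$ be the projection. For $x\in\g_\ev^*$, put $\varphi_x(v)=\sigma(v)(x)$. Then $\varphi_x(\vac)=1$, and $\psi=\varphi_x$ satisfies
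\begin{equation}\label{eq:Wh}
\psi\circ a(-1)=x(a)\psi,\qquad\psi\circ a(-n)=0\qquad(a\in\g,\ n\geq2).
\end{equation}
The associated variety of $V$ is
$$X_\g=\{x\in\g_\ev^*\mid\varphi_x(\mc{I}_\g)=0\}.$$
For a Levi subalgebra $\lev$, we denote by $X_\lev\subset\lev_\ev^*$ the associated variety of $L_{\kappa'}(\lev)$, and we set
$$Y_\lev=G.(X_\lev+\p_\ev^\perp)\subset\g_\ev^*.$$
This is a closed cone, since $X_\lev+\p_\ev^\perp$ is a closed cone stable under a parabolic subgroup.

\begin{Lem}\label{Lem:center}
The ideal $\mc{I}_\g$ is generated by $\mc{I}'=\mc{I}_\g\cap V^\kappa(\g')$ under the action of $t^{-1}\h[t^{-1}]$. In particular:
\begin{enumerate}
\item $X_\g$ is the preimage of the zero locus $X'\subset(\g'_\ev)^*$ of $\sigma(\mc{I}')$. It contains $\cc(\g)$ and is stable under translation by $\cc(\g)$.
\item For $\lam\in\cc(\g)$, the twist of a $V$-module by $a(n)\mapsto a(n)+\delta_{n,0}\lam(a)$ is a $V$-module.
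\end{enumerate}
\end{Lem}

\begin{proof}
Let $(d_i)$ be a basis of a complement of $\h\cap\g'$ in $\h$. The center of $\g$ is the $B$-orthogonal of $\g'$, and $\kappa(c,\cdot)=B(c,\cdot)$ for central $c$. So there are central elements $c_i$ with $\kappa(c_i,\g')=0$ and $\kappa(c_i,d_j)=\delta_{ij}$. On
$$V^\kappa(\g)=\C[d_i(-n)\mid n\geq1]\otimes V^\kappa(\g'),$$
the operator $c_i(n)$ acts as $n\,\partial/\partial d_i(-n)$. The ideal $\mc{I}_\g$ is stable under these derivations and under the $d_i(-n)$. Hence it equals $\C[d_i(-n)]\otimes\mc{I}'$. This gives (1). Part (2) follows because the twist does not change the fields of $V^\kappa(\g')$.
\end{proof}

\section{The support of an ordinary module}
For a finite-dimensional simple $\g$-module $E$, let $\mathbf{L}(E)$ be the simple $\Z_{\geq0}$-graded $\affg$-module with top component $E$. The next result says that the associated variety of such a $V$-module is all of $X_\g$. This is known for Lie algebras at admissible levels \cite{A15}, and Villarreal \cite{Vil} compared the dimensions of the two varieties for quasi-lisse vertex algebras.

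\begin{Th}\label{Th:support}
Assume that $M=\mathbf{L}(E)$ is a $V$-module. For every $x\in X_\g$, there is a linear form $\psi$ on $M$ which satisfies \eqref{eq:Wh} and is nonzero on $E$.
\end{Th}

\begin{proof}
Let $M'$ be the contragredient of $M$. Its top component is $E^*$. Apply skew-symmetry and adjunction of intertwining operators \cite[\S\S5.4--5.5]{FHL} to the action of $V$ on $M$, and identify $V$ with its contragredient. We obtain an intertwining operator $\mc{Y}$ of type $\binom{V}{M'\;M}$, whose leading coefficient on $E^*\otimes E$ is a nonzero multiple of the natural pairing times $\vac$. After removing a fixed power of the variable $w$, it restricts to a map
$$\Phi\colon E^*\otimes M\longrightarrow V((w)).$$
By the commutator formula, $\Phi$ commutes with $\affg$ if $a(n)$ acts on $E^*$ as $w^na$.

Put $u=w^{-1}$ and $\mf{q}=t^{-1}\g[t^{-1}]$. Let $\chi$ be the character of $\mf{q}$ appearing in \eqref{eq:Wh}. Let $Q$ be the space of $(\mf{q},\chi)$-coinvariants of $E^*[u]\otimes M$. Since $M=U(\mf{q})E$, the $\C[u]$-module $Q$ is generated by the finite-dimensional space $E^*\otimes E$. Moreover, $\varphi_x\circ\Phi$ induces a nonzero $\C[u]$-linear map $Q\to\C((w))$. So $Q$ has positive rank, and $Q/uQ\neq0$.

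At $u=0$ the action of $\mf{q}$ on $E^*$ is trivial. Hence $Q/uQ$ is the tensor product of $E^*$ with the $(\mf{q},\chi)$-coinvariants of $M$. The latter are therefore nonzero, and they are spanned by the image of $E$.
\end{proof}

\section{Semisimple points and Wakimoto realizations}
We fix in this section $\lam\in\h^*$ and $\lev=\g^\lam$.

\subsection{The big cell}
Let $\mc{U}$ be the unipotent supergroup with Lie superalgebra $\n_-$, identified with $\n_-$ by the exponential map. It is the big cell for $\p$, so $\g$ acts on it by polynomial vector fields, with isotropy algebra $u.\p$ at $u$. The group $L$ acts linearly. We choose homogeneous linear coordinates $\gamma_i$ on $\mc{U}$. They all have {\em positive} $\eta$-degree. Consider the morphism of superschemes
$$\mu\colon\mc{U}\times\n^\perp\longrightarrow\g^*,\qquad(u,\zeta)\longmapsto u.\zeta,$$
where $\n^\perp=\lev^*\oplus\p^\perp$, and set $\Sigma=\mc{U}\times(\lam+\p^\perp)$. The orbit $\Omega=G.\lam\cong G/L$ is closed in $\g_\ev^*$.

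\begin{Lem}\label{Lem:etale}
The morphism $\mu$ is \'etale at every point of $\Sigma$. It maps the variety underlying $\Sigma$ isomorphically onto an open subset $\Omega^\circ$ of $\Omega$. It embeds $\Sigma$ as a closed subscheme of the complement of $\Omega\setminus\Omega^\circ$ in $\g^*$.
\end{Lem}

\begin{proof}
The differential of $\mu$ at $(1,\zeta)$ is bijective if the pairing $(a,b)\mapsto\zeta([a,b])$ on $\n_-\times\n$ is nondegenerate. For $\zeta\in\lam+\p_\ev^\perp$, this pairing is triangular with respect to the $\eta$-degree. Its diagonal part is $\lam([a,b])$, which is nondegenerate. The first assertion follows by $\mc{U}$-equivariance.

Next, $\lam+\p_\ev^\perp=\exp(\n_\ev).\lam$, so the second assertion is the usual description of the big cell of $G/L$. Thus $\mu|_\Sigma$ is an unramified morphism to the indicated open set, and a closed embedding on reduced schemes. It is therefore a closed embedding.
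\end{proof}

\subsection{The Wakimoto homomorphism}
Let $\mc{A}$ be the $\beta\gamma$--$bc$ system of $\mc{U}$. It is generated by the $\gamma_i$, of conformal weight $0$, and conjugate fields $\beta_i$, of conformal weight $1$. Wakimoto realizations in general type are due to Feigin and Frenkel \cite{FF}; see \cite{Wak} for basic Lie superalgebras. We include a proof of the parabolic version for an arbitrary datum.

\begin{Pro}\label{Pro:Wakimoto}
There is a graded homomorphism
$$\omega\colon V^\kappa(\g)\longrightarrow\mc{A}\otimes V^{\kappa'}(\lev)$$
which induces $\mu^*$ on Zhu's $C_2$-algebras. Here $b\in\lev$ corresponds to the function $\zeta(b)$, and the $\beta_i$ to fiberwise linear coordinates on $\mc{U}\times\p^\perp$. For $a\in\lev_\ev$ we have $\omega(a)=a^{\mc{A}}+a$, where $a^{\mc{A}}$ is the bilinear expression in the $\beta_i,\gamma_j$ attached to the linear action of $a$ on $\mc{U}$.
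\end{Pro}

\begin{proof}
As in \cite{AG}, let $\mc{V}$ be the $\affg$-module induced from the $\g[t]$-module $\C[J_\infty\mc{U}]$ of functions on the arc space. It is a vertex superalgebra containing $V^\kappa(\g)$ and $\C[J_\infty\mc{U}]$, with
$$\mc{V}_0=\C[\mc{U}],\qquad\mc{V}_1=(\C[\mc{U}]\otimes\g)\oplus\Omega^1(\mc{U}),\qquad R_{\mc{V}}=\C[\mc{U}\times\g^*].$$
Write $\partial/\partial\gamma_i=\sum_jf_{ij}a_j$, with $(a_j)$ a basis of $\n_-$ and $f_{ij}\in\C[\mc{U}]$. Put $\beta_i=\sum_j(f_{ij})_{(-1)}a_j$. This construction is $L$-equivariant, and $(\beta_i)_{(0)}\gamma_j=\delta_{ij}$. The element $(\beta_i)_{(1)}\beta_j$ is a function. The element $(\beta_i)_{(0)}\beta_j$ lies in $(\C[\mc{U}]\otimes\n_-)\oplus\Omega^1(\mc{U})$ and acts trivially on functions, so it is a one-form. Both have negative $\eta$-degree, so both vanish. Hence $\mc{A}\subset\mc{V}$.

The nonnegative modes of the $\beta_i$ and $\gamma_i$ act locally nilpotently on $\mc{V}$, because the $\eta$-degree is bounded below in each conformal weight. Therefore $\mc{V}=\mc{A}\otimes\mc{C}$, where $\mc{C}$ is the commutant of $\mc{A}$, and $\mc{C}_0=\C$. The algebra $R_{\mc{C}}$ is the Poisson commutant of $R_{\mc{A}}$ in $R_{\mc{V}}$. It is freely generated by the functions $(u,\xi)\mapsto\xi(u.b)$, $b\in\p$. So $\mc{C}$ is a quotient of $V^{\kappa''}(\p)$ for some invariant form $\kappa''$. Comparing dimensions in each conformal weight and $\eta$-degree, we get $\mc{C}=V^{\kappa''}(\p)$.

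By $T$-invariance, $\kappa''(\n,\p)=0$. So there is a surjection $\mc{C}\to V^{\kappa''}(\lev)$, and we define $\omega$ as the composite of $V^\kappa(\g)\subset\mc{A}\otimes\mc{C}$ with this surjection. The assertion on $C_2$-algebras follows on putting $\zeta=u^{-1}.\xi$.

For $a\in\lev_\ev$, the function $a_{(1)}\beta_i$ vanishes for degree reasons. Hence $a-a^{\mc{A}}\in\mc{C}_1$, and evaluation at $u=1$ gives $\omega(a)=a^{\mc{A}}+a$. The currents $a^{\mc{A}}$ have level $-\str_\n(\ad a\ad b)$, while $\kappa_\g=\kappa_\lev+2\str_\n$ on $\h$. Thus $\kappa''=\kappa'$ on $\h$. An invariant form on $\lev$ is determined by its restriction to $\h$, so $\kappa''=\kappa'$ on $\lev$.
\end{proof}

\subsection{A lower bound for the associated variety}
For simple Lie algebras and maximal parabolic subalgebras, the following criterion is due to Adamovi\'c, Dai and Sun \cite[\S2]{ADS}, who derive it from a study of singular vectors.

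\begin{Pro}\label{Pro:lower}
The following conditions are equivalent:
\begin{enumerate}
\item $\lam\in X_\g$;
\item $\omega$ induces an embedding $V\hookrightarrow\mc{A}\otimes L_{\kappa'}(\lev)$;
\item $Y_\lev\subset X_\g$.
\end{enumerate}
\end{Pro}

\begin{proof}
Passing to $C_2$-algebras shows that (2) implies (3). Condition (3) implies (1) because $\lam\in\cc(\lev)\subset X_\lev$.

Assume (1). Put $W=\mc{A}\otimes V^{\kappa'}(\lev)$, and let $\varphi\colon W\to R_W\to\C$ be the evaluation at $(1,\lam)$. Then $\varphi\circ\omega=\varphi_\lam$. Let $W^{(j)}$ be the span of the vectors
\begin{equation}\label{eq:monomial}
a=a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}\vac,\qquad a^i\in\ker\varphi,\quad n_i\geq0,\quad r+\sum n_i\geq j.
\end{equation}
The creation parts of the fields $a^i(z)$ have their image in $\ker\varphi$. So for $a$ as in \eqref{eq:monomial} and $b\in W$, only the annihilation parts contribute to $\varphi(a(z)b)$, and this series lies in $z^{-j}\C[z^{-1}]$. Thus
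\begin{equation}\label{eq:decay}
\varphi(a_{(n)}b)=0\qquad\text{for }a\in W^{(j)},\ b\in W,\ j>n+1.
\end{equation}

We claim that $W=\omega(V^\kappa(\g))+W^{(j)}$ for all $j$. Let $\mf{m}\subset R_W$ be the maximal ideal of $(1,\lam)$. By Lemma \ref{Lem:etale}, $R_W=\mu^*S(\g)+\mf{m}^i$ for all $i$. Let $F^\bullet W$ be Li's filtration \cite{Li}. The space $\gr^pW$ is spanned by products of derivatives of elements of $R_W$, with $p$ derivatives in all. Approximating each of these elements modulo $\mf{m}^{j+p}$ gives
$$F^pW\subset\omega(V^\kappa(\g))+W^{(j)}+F^{p+1}W.$$
Since $F^jW\subset W^{(j)}$, the claim follows.

The ideal $J$ of $W$ generated by $\omega(\mc{I}_\g)$ is spanned by the vectors $a_{(n)}\omega(v)$ with $a\in W$, $v\in\mc{I}_\g$. By the claim and \eqref{eq:decay}, we have $\varphi(J)\subset\varphi_\lam(\mc{I}_\g)=0$. So $J$ is proper. As an $\mc{A}$-submodule of $W$, it has the form $\mc{A}\otimes J_\lev$, and $J_\lev$ is a proper graded ideal. Hence $J_\lev\subset\mc{I}_\lev$. The resulting homomorphism is injective because $V$ is simple.
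\end{proof}

As a first application, we extend the main theorem of \cite{AJM} to superalgebras.

\begin{Co}
$V^\kappa(\g)$ is simple if and only if $X_\g=\g_\ev^*$.
\end{Co}

\begin{proof}
Only one implication needs a proof. If $X_\g=\g_\ev^*$, take $\lam$ with $\g^\lam=\h$. The Heisenberg vertex algebra $V^{\kappa'}(\h)$ is simple, so $\omega(\mc{I}_\g)=0$. But $\gr\omega=(J_\infty\mu)^*$ is injective by Lemma \ref{Lem:etale}. Hence $\mc{I}_\g=0$.
\end{proof}

\section{Reduction to a Levi subalgebra}
This section is devoted to the opposite inclusion.

\begin{Th}\label{Th:Levi}
Let $(\g,\kappa,G)$ be a datum, let $\nu\in X_\g\cap\Lambda$, and put $\lev=\g^\nu$. Then
$$X_\g=G.(X_\lev+\p_\ev^\perp).$$
\end{Th}

We use the notation of the previous section with $\lam=\nu$. For a scalar $c$, let $W_c$ be the tensor product of $\mc{A}$ with the twist of $L_{\kappa'}(\lev)$ by $c\nu\in\cc(\lev)$. By Lemma \ref{Lem:center} and Proposition \ref{Pro:lower}, it is a $\Z_{\geq0}$-graded $V$-module. Its top component is a $\g$-module $P_c$ with underlying space $\C[\mc{U}]$. The action of $\affg$ depends polynomially on $c$.

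\subsection{Relations on the top component}
Let $\mc{O}=\C[\hbar]_{(\hbar)}$. Let $A=\bigoplus_{d\geq0}A_d$ be the $\mc{O}$-subalgebra of $\mc{O}\otimes U(\g[t^{-1}])$ generated by the elements $\hbar a(-n)$, $n\geq0$, placed in degree $n$. We identify $A/\hbar A$ with the algebra of functions on arcs $\xi(z)=\sum_{n\geq0}\xi_nz^n$ in $\g^*$, by sending $\hbar a(-n)$ to $\xi_n(a)$. We take $c=1/\hbar$, working over $\C(\hbar)$, and consider the restriction map
$$\pi\colon A\longrightarrow\Hom_{\C(\hbar)}(P_{1/\hbar},W_{1/\hbar}).$$
The next statement is an affine counterpart of the computation of annihilators of induced modules in \cite{BB}.

\begin{Pro}\label{Pro:relation}
Let $f\in S(\g_\ev)$ be a homogeneous polynomial vanishing on $Y_\lev$. Let $\tilde f$ be obtained from $f$ by substituting $\hbar a(-1)$ for $a$, in any order. Then there are $N\geq1$ and $u\in A$ such that
$$\tilde f^N-\hbar u\in\ker\pi+\sum_{a\in\g,\ n\geq2}\hbar a(-n)A.$$
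\end{Pro}

\begin{proof}
{\em Step 1: reduction modulo $\hbar$.} Write $\gamma_i(z)=\sum\gamma_{i,n}z^{-n}$ and $\beta_i(z)=\sum\beta_{i,n}z^{-n-1}$. Let $C=\bigoplus_dC_d$ be the $\mc{O}$-span of the restrictions to $P_{1/\hbar}$ of the monomials in
$$\gamma_{i,-n},\quad\hbar\beta_{i,-n}\quad(n\geq0),\qquad\hbar b(-n)\quad(b\in\lev,\ n\geq1).$$
It is a free $\mc{O}$-module, and
$$C/\hbar C=\C[\gamma_{i,-n},\hbar\beta_{i,-n}\mid n\geq0]\otimes\gr L_{\kappa'}(\lev),$$
where $\gr$ refers to the PBW filtration. The last factor is the quotient of $\C[J_\infty\lev^*]$ by a differential ideal containing $\sigma(\mc{I}_\lev)$.

All modes of $\gamma_i(z)$, $\hbar z\beta_i(z)$ and $\hbar zb(z)$ preserve $C$. Modulo $\hbar$ they supercommute, the positive modes act by zero, and the twisted zero mode $\hbar b(0)$ acts as $\nu(b)$. These three series thus identify $C/\hbar C$ with the functions on a closed subscheme $Z$ of the space of arcs in $\mc{U}\times\n^\perp$ that start in $\Sigma$. At a $\C$-point of $Z$, the $\lev^*$-component of the arc is $\nu+z\theta(z)$, where $\theta$ is an arc in $X_\lev$. This component is again an arc in $X_\lev$, since $X_\lev$ is a cone stable under translation by $\nu$.

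For $a\in\g$, the vector $\omega(a)$ is a combination of the $\beta_i$, the $b\in\lev$ and the $\partial\gamma_i$, with coefficients in $\C[\mc{U}]$. The terms in $\partial\gamma_i$ contribute multiples of $\hbar$ to $\hbar z\,\omega(a)(z)$. Hence $\pi(A)\subset C$, and the reduction $\bar\pi\colon A/\hbar A\to C/\hbar C$ is the pullback by $J_\infty\mu$.

\smallskip
{\em Step 2: $G$-finite vectors modulo $\hbar$.} The Lie algebra $\g_\ev$ acts on $C$ by commutators with the $a(0)$. Indeed, left and right composition with $\hbar a(0)$ preserve $C$ and agree modulo $\hbar$. The map $\pi$ is equivariant for this action.

Put $Q_d=\bar\pi(A_d/\hbar A_d)$. It is a $G$-equivariant finitely generated $S(\g_\ev)$-module, killed by a power of the ideal of $\Omega$. We view it as a sheaf supported on $\Omega$. As $\mu$ is \'etale along $\Sigma$, the space $C_d/\hbar C_d$ is generated by $Q_d$ over $C_0/\hbar C_0=\C[\Sigma]$. The last assertion of Lemma \ref{Lem:etale} now gives
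$$C_d/\hbar C_d=\Gamma(\Omega^\circ,Q_d).$$

We claim that, for every finite-dimensional $G$-module $F$,
\begin{equation}\label{eq:finite}
\Hom_{\g_\ev}(F,Q_d)=\Hom_{\g_\ev}(F,\Gamma(\Omega^\circ,Q_d)),
\end{equation}
and that this space is finite-dimensional. As functors of the equivariant sheaf, the left side is exact and the right side is left exact. Filtering by the powers of the ideal of $\Omega$, we may therefore replace $Q_d$ by a homogeneous vector bundle $\mc{E}$ on $G/L$. A $\g_\ev$-invariant section of $F^*\otimes\mc{E}$ over $\Omega^\circ$ is determined by its value at $\nu$. This value is fixed by the connected group $L$, so the section extends to a $G$-invariant section over $\Omega$. The claim follows.

\smallskip
{\em Step 3: saturation.} The $\mc{O}$-module $\Hom_{\g_\ev}(F,C_d)$ is free, being a submodule of a free module. Its reduction modulo $\hbar$ embeds into the space \eqref{eq:finite}, so its rank is finite. By complete reducibility, $\Hom_{\g_\ev}(F,A_d)$ maps onto the space \eqref{eq:finite}. By Nakayama's lemma, it maps onto $\Hom_{\g_\ev}(F,C_d)$. So $\pi(A)$ contains every finite-dimensional $G$-submodule of $C$. Every element of $A$ lies in a finite-dimensional $G$-submodule, and it follows that
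\begin{equation}\label{eq:saturated}
\pi(A)\cap\hbar C=\hbar\,\pi(A).
\end{equation}

Let $d=\deg f$, and let $f_d\in A/\hbar A$ be the coefficient of $z^d$ in $f(\xi(z))$. By Step 1, $J_\infty\mu$ sends the $\C$-points of $Z$ to arcs in $Y_\lev$. So $\bar\pi(f_d)$ vanishes at all of them. By the Nullstellensatz for countably generated $\C$-algebras, $\bar\pi(f_d^N)=0$ for some $N$. By \eqref{eq:saturated}, every lift of $f_d^N$ lies in $\ker\pi+\hbar A$. Finally, $f_d\equiv f(\xi_1)$ modulo the coordinates of the $\xi_n$ with $n\geq2$, and the proposition follows.
\end{proof}

\subsection{Large finite-dimensional modules}
In the super case $\nu$ need not be dominant for any choice of $\p$. For this reason we pass from $P_m$ to a finite-dimensional module by derived Zuckerman functors.

\begin{Lem}\label{Lem:Em}
For every large integer $m$, there is a finite-dimensional simple $\g$-module $E_m$, equipped with a norm, such that:
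\begin{enumerate}
\item $\Ann_{U(\g)}P_m\subset\Ann_{U(\g)}E_m$;
\item each $a\in\g$ acts on $E_m$ with operator norm $O(m)$ as $m\to\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
The weight $\nu$ is a character of $L$. By Proposition \ref{Pro:Wakimoto}, we have an isomorphism of $L$-modules
$$P_m\cong\C_{m\nu}\otimes{\textstyle\bigwedge}(\n_\od)\otimes S(\n_\ev).$$
Consider
$$\Gamma^i=H^i(\g_\ev,\lev_\ev;\C[G]\otimes P_m),$$
where $\g_\ev$ acts by right translations on $\C[G]$ and by the given action on $P_m$. The formula $(u\cdot s)(g)=(g^{-1}.u)s(g)$ defines an action of $U(\g)$ on $\C[G]\otimes P_m$ which commutes with this one. So $\Gamma^i$ is a $\g$-module. It is killed by the $G$-stable ideal $\Ann P_m$. On $\g_\ev$, this action agrees with the differential of the action of $G$ by left translations \cite{DV}.

Choose positive roots for $\g_\ev$ containing those of $(\n_-)_\ev$, with half sum $\rho$. Let $F_\tau$ be the simple $G$-module of highest weight $\tau$. The Euler characteristic of the standard complex gives
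\begin{equation}\label{eq:Euler}
\sum_i(-1)^i[\Gamma^i:F_\tau]=\sum_j(-1)^j\dim\Hom_L\bigl(F_\tau\otimes{\textstyle\bigwedge}^j(\n_\ev),\ \C_{m\nu}\otimes{\textstyle\bigwedge}(\n_\od)\bigr).
\end{equation}
By Weyl's character formula, $\sum_j(-1)^jF_\tau\otimes\bigwedge^j(\n_\ev)$ is the alternating sum of the simple $L$-modules whose highest weights have the form $w(\tau+\rho)-\rho$.

Let $\delta$ run through the $L$-highest weights of $\bigwedge(\n_\od)$, one of which is $0$. For large $m$, all the weights $m\nu+\delta+\rho$ lie in one open Weyl chamber. Choose $\tau$ such that $\tau+\rho$ is conjugate to $m\nu+\rho$. Then exactly one $w$ contributes to \eqref{eq:Euler}, and the sum is nonzero. So $F_\tau$ occurs in some $\Gamma^i$, and $|\tau|=O(m)$.

Let $E_m$ be a simple quotient of the $\g$-submodule generated by a copy of $F_\tau$. It satisfies (1), and it is a quotient of
$$U(\g)\otimes_{U(\g_\ev)}F_\tau=\bigoplus_Ia_I\otimes F_\tau,$$
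where the $a_I$ are the ordered square-free monomials in a basis of $\g_\od$. Give $F_\tau$ a Hermitian norm invariant under a compact form of $G$. Each element of $\g_\ev$ then acts on $F_\tau$ with norm $O(m)$. Put $\|\sum a_I\otimes e_I\|=\max_Im^{|I|}\|e_I\|$. For $a\in\g$, we have $aa_I=\sum_Ja_Ju_J$ with $u_J\in U(\g_\ev)$ and $|J|+\deg u_J\leq|I|+1$. So $a$ has norm $O(m)$, and the quotient norm on $E_m$ satisfies (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Levi}]
By Proposition \ref{Pro:lower}, it suffices to show that $X_\g\subset Y_\lev$.

Put $M_m=\mathbf{L}(E_m)$. Let $u$ be a homogeneous combination of products of modes of fields of $V^\kappa(\g)$. As $M_m$ is simple, $uE_m=0$ if and only if $u'uE_m=0$ for all $u'\in U(\affg)$ of the opposite degree. The operator $u'u$ acts on the top component of any $\Z_{\geq0}$-graded module through an element of $U(\g)$ which is independent of the module. So Lemma \ref{Lem:Em}~(1) shows that
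$$uP_m=0\text{ in }W_m\quad\Longrightarrow\quad uE_m=0\text{ in }M_m.$$
This has two consequences. First, $M_m$ is a $V$-module. Second, any given element of $\ker\pi$, specialized at $\hbar=1/m$, kills $E_m$ for large $m$.

Let $y\in X_\g$, and let $f$, $N$, $u$ be as in Proposition \ref{Pro:relation}. Apply Theorem \ref{Th:support} to $M_m$ and to the point $my\in X_\g$. We get a linear form $\psi$, nonzero on $E_m$. At $\hbar=1/m$ it satisfies $\psi\circ\hbar a(-1)=y(a)\psi$. Hence
$$f(y)^N\psi(e)=\frac1m\psi(ue)\qquad\text{for all }e\in E_m.$$
Write $u$ as a combination of monomials with the zero modes on the right. Then $\psi(ue)=\psi(u_ye)$, where $u_y$ is a noncommutative polynomial in the $\hbar a(0)$ with coefficients in $\mc{O}$, independent of $m$. By Lemma \ref{Lem:Em}~(2), the norm of $u_y$ on $E_m$ is bounded as $m\to\infty$. Taking norms in $E_m^*$ gives $|f(y)|^N=O(1/m)$. So $f(y)=0$, and $y\in Y_\lev$.
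\end{proof}

\section{Irreducibility in the absence of real semisimple points}
In this section we assume that $\g'_\ev$ is the Lie algebra of a closed connected subgroup $G'$ of $G$. This holds if the datum is rational, or if $\g=\g'$.

\begin{Th}\label{Th:elliptic}
If $X_\g\cap\h_\R^*\subset\cc(\g)$, then $X_\g$ is irreducible.
\end{Th}

We shall use the following form of the analytic Fredholm theorem.

\begin{Lem}\label{Lem:Fredholm}
Let $\mc{T}(q)\colon\mc{H}_1\to\mc{H}_2$ be bounded operators between Hilbert spaces, depending polynomially on $q\in\C$. Assume that each $\mc{T}(q)$ has finite-dimensional kernel and closed range. If $\mc{T}(q)$ kills a nonzero element of $\mc{H}_1[[q]]$, then $\ker\mc{T}(q)\neq0$ for every $q\in\C$.
\end{Lem}

\begin{proof}
Fix $q_0$. The block of $\mc{T}(q)$ from $(\ker\mc{T}(q_0))^\perp$ to the range of $\mc{T}(q_0)$ is invertible for $q$ near $q_0$. By holomorphic row and column operations, $\mc{T}(q)$ becomes the direct sum of this block and of a holomorphic family $\tau(q)$ defined on the finite-dimensional space $\ker\mc{T}(q_0)$. So $\mc{T}(q)$ fails to be injective exactly where the top exterior power of $\tau(q)$ vanishes. The set of such $q$ is therefore either discrete or all of $\C$. For $q_0=0$, the formal solution shows that the Taylor series of this exterior power is zero.
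\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:elliptic}]
By Lemma \ref{Lem:center}, it suffices to prove that $X'$ is irreducible. Suppose that $X'=X_1\cup X_2$, where $X_1$ and $X_2$ are proper closed $G'$-stable cones. Choose $x_0\in X_1\setminus X_2$ and $y_0\in X_2\setminus X_1$. We use the same letters for lifts of these points to $X_\g$.

Let $K$ be a maximal compact subgroup of $G'$ meeting $T$ in a maximal torus of $K$, and let $\mf{k}$ be its Lie algebra. Every element of $i\mf{k}^*$ is conjugate to the restriction of an element of $\h_\R^*$. By the hypothesis, $X'\cap i\mf{k}^*=\{0\}$. Choose equations $p_j$ of $X'$ which are homogeneous of the same degree. Put $p=\sum_jp_j\bar p_j$, where the conjugation is relative to the real form $i\mf{k}^*$. Then $p$ is homogeneous, vanishes on $X'$, and is positive on $i\mf{k}^*\setminus\{0\}$.

\smallskip
{\em Step 1: a module supported on conics.} Consider the smooth module
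$$M=U(\widehat{\g'})/U(\widehat{\g'})\,t^2\g'[t].$$
Let $H$ be the quotient of $M$ by the sum of $t^{-2}\g'[t^{-1}]M$ and of all the spaces $v_{(n)}M$ with $v\in\mc{I}'$. For $a\in\g'$, left multiplication by $a(-1)$ and $a(0)$, and right multiplication by $a(1)$, descend to $H$. For even $a$, these operators make $H$ a module over the filtered algebra
$$\mc{D}=U\bigl(\g'_\ev[t^{-1}]/t^{-2}\g'_\ev[t^{-1}]\bigr)\otimes S(\g'_\ev).$$
We view $\gr\mc{D}=S(\g'_\ev)^{\otimes3}$ as the algebra of functions of $(y,\xi,x)$, these variables corresponding to the modes $-1,0,1$.

For the PBW filtration, $\gr H$ is a quotient algebra of $S(\g')^{\otimes3}$. So $H$ is generated over $\mc{D}$ by finitely many elements $u_1=1,u_2,\dots,u_r$. Let $v\in\mc{I}'$ have conformal weight $d$. The part of PBW degree $d$ of the relation $v(z)\cdot1=0$ is
$$\sigma(v)(y+z^{-1}\xi+z^{-2}x)=0.$$
Hence the characteristic variety of $H$ is contained in
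$$\mc{Z}=\{(y,\xi,x)\mid y+z^{-1}\xi+z^{-2}x\in X'\text{ for all }z\in\C^*\}.$$

We single out some homogeneous polynomials vanishing on $\mc{Z}$. Let $\Theta_0$ be the coefficient of $z^{-\deg p}$ in $p(y+z^{-1}\xi+z^{-2}x)$. Note that $\Theta_0(0,\xi,0)=p(\xi)$. Next, choose equations $f_1,\dots,f_l$ of $X_1$, homogeneous of the same degree. Choose a homogeneous $f_0$ which vanishes on $X_2$ but not at $x_0$. Put
$$\Theta_j=f_j(y)f_0(x),\qquad1\leq j\leq l.$$
The curve attached to a point of $\mc{Z}$ is irreducible, so it lies in $X_1$ or in $X_2$. That closed cone then contains both $x$ and $y$. Thus $\Theta_j$ vanishes on $\mc{Z}$.

The characteristic variety does not depend on the good filtration. We use the one in which all the $u_i$ have degree $0$. Then there is $N\geq1$ such that, for lifts $\tilde\Theta_j\in\mc{D}$ of the $\Theta_j$, we have
\begin{equation}\label{eq:relations}
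\tilde\Theta_j^Nu_i=\sum_{i'}D^j_{ii'}u_{i'},\qquad D^j_{ii'}\in\mc{D},\quad\deg D^j_{ii'}<N\deg\Theta_j\qquad(0\leq j\leq l).
\end{equation}

\smallskip
{\em Step 2: a formal solution.} We pair two Whittaker vectors, as is done for Verma modules in \cite{Bra}. By means of the nondegenerate invariant form of $V$, the linear form $\varphi_{-x_0}$ is represented by vectors $v_n\in V_n$, $n\geq0$. They satisfy
$$v_0=\vac,\qquad a(1)v_n=x_0(a)v_{n-1},\qquad a(m)v_n=0\quad(m\geq2),$$
where $v_{-1}=0$. For $u\in U(\widehat{\g'})$ and $g\in K$, put
$$F_u(g)=\sum_{n\geq0}q^n\varphi_{qy_0}(g\,u\,v_n).$$
This defines $F_u\in C^\infty(K)[[q]]$, which depends only on the image of $u$ in $H$. For $a\in\g'_\ev$ we have
$$F_{a(-1)u}(g)=q\,(g^{-1}.y_0)(a)F_u(g),\qquad F_{a(0)u}=\partial_aF_u,\qquad F_{ua(1)}=q\,x_0(a)F_u,$$
where $\partial_a$ is the left-invariant complex vector field attached to $a$.

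Say that an operator has {\em weight at most $e$} if it has the form $\sum_{i=0}^eq^iD_i$, where $D_i$ is a matrix of differential operators on $K$ of order at most $e-i$. By the above formulas, an element of $\mc{D}$ of degree $e$ acts through an operator of weight at most $e$. Put $e=N\deg\Theta_0$ and $e'=N\deg\Theta_1$. By \eqref{eq:relations}, the vector $F=(F_{u_1},\dots,F_{u_r})$ satisfies a system of the form
\begin{align}
\bigl(p(\partial)^N+R_0(q)\bigr)F&=0,\label{eq:system0}\\
\bigl(q^{e'}f_0(x_0)^Nf_j(g^{-1}.y_0)^N+R_j(q)\bigr)F&=0\qquad(1\leq j\leq l).\label{eq:system1}
\end{align}
Here $R_0(q)$ has weight at most $e$ and order less than $e$. For $j\geq1$, the operator $R_j(q)$ has weight at most $e'-1$. This formal solution is nonzero, since $F_{u_1}=1$ at $q=0$.

\smallskip
{\em Step 3: large values of $q$.} By the choice of $p$, the operator in \eqref{eq:system0} is elliptic of order $e$ for every $q$. Let $s=\max(e,e')$, and let $\|\cdot\|_i$ denote the Sobolev norms on $K$. The left sides of \eqref{eq:system0} and \eqref{eq:system1} define an operator
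$$\mc{T}(q)\colon H^s(K)^r\longrightarrow H^{s-e}(K)^r\oplus L^2(K)^{rl}.$$
By the elliptic estimate, it has finite-dimensional kernel and closed range. By Lemma \ref{Lem:Fredholm}, the system has a nonzero solution for every $q\in\C$.

Let $q\geq1$ be real, and let $F$ be a solution with $\|F\|_0=1$. Below, $C$ denotes constants independent of $q$ and $F$. The elliptic estimate for $p(\partial)^N$ and equation \eqref{eq:system0} give
$$\|F\|_s\leq C+C\sum_{i=1}^eq^i\|F\|_{s-i}.$$
The interpolation inequalities $\|F\|_i\leq C\|F\|_s^{i/s}$ then yield $\|F\|_s\leq Cq^s$. Hence $\|F\|_i\leq Cq^i$ for $0\leq i\leq s$, and so $\|R_j(q)F\|_0\leq Cq^{e'-1}$ for $j\geq1$. Now \eqref{eq:system1} implies
$$|f_0(x_0)|^{2N}\int_K\sum_{j=1}^l|f_j(g^{-1}.y_0)|^{2N}\,|F(g)|^2\,dg\leq\frac{C}{q^2}.$$
The compact set $K.y_0$ does not meet $X_1$. So the left side is bounded below by a positive constant independent of $q$. This is a contradiction for large $q$.
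\end{proof}

\section{Proof of Theorem \ref{Th:main}}
We prove the following more precise statement.

\begin{Th}\label{Th:general}
Let $(\g,\kappa,G)$ be a datum which is rational, or for which $\g=D(2,1;a)$. Choose $\lam\in X_\g\cap\h^*$ such that $\lev=\g^\lam$ has minimal dimension. Then there is a nilpotent $L$-orbit $\OO\subset\lev_\ev^*$ such that
$$X_\lev=\cc(\lev)+\overline{\OO},\qquad X_\g=Y_\lev=\overline{G.(\cc(\lev)+\OO)}.$$
\end{Th}

\subsection{Some general facts}
By Proposition \ref{Pro:lower}, we have $\cc(\lev)\subset X_\lev\subset X_\g$. Let $\lam'\in X_\lev\cap\h^*$. Then $\lam'+c\lam\in X_\g$ for all $c\in\C$, and for generic $c$ the stabilizer of this point is $\lev^{\lam'}$. By minimality, $\lev^{\lam'}=\lev$. Hence
\begin{equation}\label{eq:minimal}
X_\lev\cap\h^*=\cc(\lev).
\end{equation}
The closed $L$-stable set $X_\lev$ contains the semisimple parts of its elements. By \eqref{eq:minimal} and Lemma \ref{Lem:center}, we get
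\begin{equation}\label{eq:product}
X_\lev=\cc(\lev)+(X_\lev\cap\mc{N}_\lev),
\end{equation}
where $\mc{N}_\lev$ is the nilpotent cone of $\lev_\ev^*$.

If $X_\lev$ is irreducible, then so is $X_\lev\cap\mc{N}_\lev$, which is therefore an orbit closure $\overline{\OO}$. For generic $\lam'\in\cc(\lev)$ and $x\in\OO$, we have $\exp(\n_\ev).(\lam'+x)=\lam'+x+\p_\ev^\perp$. So $Y_\lev$ is then the closure of $G.(\cc(\lev)+\OO)$. It remains to prove two assertions:
\begin{itemize}
\item[(a)] $X_\lev$ is irreducible;
\item[(b)] $X_\g=Y_\lev$.
\end{itemize}

\subsection{Rational data}\label{subsec:rational}
Assertion (a) follows from \eqref{eq:minimal} and Theorem \ref{Th:elliptic}, applied to $\lev$. The subspace $\cc(\lev)$ is defined over $\Q$, so $\cc(\lev)\cap\Lambda$ is Zariski dense in it. Hence there is $\nu\in\cc(\lev)\cap\Lambda$ with $\g^\nu=\lev$. Since $\nu\in X_\g$, assertion (b) follows from Theorem \ref{Th:Levi}.

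\subsection{The superalgebra $D(2,1;a)$ for irrational $a$}
Take $G=SL_2\times SL_2\times SL_2$, so that $\Lambda=\bigoplus_{i=1}^3\Z\eps_i$. The roots are $\pm2\eps_i$ and $\pm\eps_1\pm\eps_2\pm\eps_3$. The form induced by $B$ on $\h^*$ is given by $B(\eps_i,\eps_j)=s_i\delta_{ij}$, where $(s_1,s_2,s_3)$ is proportional to $(1,a,-1-a)$. Thus
$$s_1+s_2+s_3=0,\qquad s_i/s_j\notin\Q\quad(i\neq j).$$
In the coordinates $\lam=\sum\lam_i\eps_i$, the space $\cc(\lev)$ is an intersection of some of the hyperplanes
$$\lam_i=0,\qquad s_1\lam_1\pm s_2\lam_2\pm s_3\lam_3=0.$$
There are four cases.

\smallskip
$\ast$ {\em $\lev$ has no odd root.} Then $\lev$ gives a rational datum, and $\cc(\lev)$ is defined over $\Q$. The argument of \S\ref{subsec:rational} applies.

\smallskip
$\ast$ {\em The roots of $\lev$ are $\pm\beta$, with $\beta$ odd.} Then $\lev_\ev=\h$, so $X_\lev=\cc(\lev)$ by \eqref{eq:minimal}. The weight $\nu=\beta$ lies in $\cc(\lev)\cap\Lambda$, and it is orthogonal to no root other than $\pm\beta$. So (b) follows from Theorem \ref{Th:Levi}.

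\smallskip
$\ast$ {\em $\lev=\g$.} Assertion (b) is trivial. Assertion (a) follows from Theorem \ref{Th:elliptic}, since $\g=\g'$.

\smallskip
$\ast$ {\em $\lev\cong\mf{sl}(2|1)\oplus\C$.} After renumbering and conjugating, $\cc(\lev)$ is the line $\ell$ defined by $\lam_1=0$ and $s_2\lam_2=s_3\lam_3$. The roots of $\lev$ are $\pm2\eps_1$ and $\pm\eps_1\pm(\eps_2-\eps_3)$. By \eqref{eq:product}, $X_\lev=\ell+\overline{\OO}$, where $\OO$ is the zero orbit or the regular nilpotent orbit of the first factor $\mf{sl}_2$. This gives (a).

Since $X_\lev\neq\lev_\ev^*$, the ideal $\mc{I}_\lev$ is nonzero. Its lowest component, of conformal weight $d>0$, contains a singular vector whose weight $\tau$ lies in the root lattice of $\lev$. The Sugawara formula gives $2d=B(\tau,\tau+2\rho_\lev)\in\Q s_1$. So $s_1\in\Q$, and therefore $s_2,s_3\notin\Q$.

The Levi subalgebras in the first two cases have smaller dimension than $\lev$. So every nonzero point of $X_\g\cap\h^*$ has a stabilizer of the present type. The preceding paragraph applies to it, and shows that its vanishing coordinate is the first one. Hence $X_\g\cap\h^*$ is the union of the Weyl group conjugates of $\ell$. Let $\mc{Q}\subset\mf{sl}_2^*\times\mf{sl}_2^*$ be the set of elements of the last two factors whose semisimple part is conjugate to a point of $\ell$. Then
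$$Y_\lev=\overline{\OO}\times\mc{Q}\subset X_\g\subset\mc{N}_{\mf{sl}_2}\times\mc{Q}.$$
This proves (b) if $\OO$ is regular.

Suppose that $\OO=\{0\}$, and let $e$ be a root vector for $2\eps_1$. It suffices to show that $e(-1)^j\vac=0$ in $V$ for large $j$. Indeed, $e$ and its conjugates then vanish on $X_\g$, so $X_\g\subset\{0\}\times\mc{Q}$.

The algebra $L_{\kappa'}(\lev)$ is the tensor product of a Heisenberg vertex algebra with $V_1=L_{\kappa'}(\mf{sl}(2|1))$, and the associated variety of $V_1$ is a point. So there is $N$ such that $b(z)^N=0$ in $\gr V_1$ for every $b$ in a basis of weight vectors of $\mf{sl}(2|1)$. This relation expresses $b(-n)^N$ through monomials $b(-n_1)\cdots b(-n_N)$ of the same conformal weight with larger $\sum n_i^2$. Hence $V_1$ is spanned by PBW monomials in which each $b(-n)$ occurs at most $N$ times. The conformal weight of such a monomial grows at least quadratically with its length, and so at least quadratically with its $\h$-weight. The vector $e(-1)^j\vac$ has $\h$-weight $2j\eps_1$ and conformal weight $j$. It therefore vanishes in $V_1$ for large $j$.

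Next, $e$ commutes with $(\n_-)_\ev$, so $e^{\mc{A}}$ involves only the odd generators of $\mc{A}$. The same count of weights shows that $e^{\mc{A}}(-1)^j\vac=0$ for large $j$. Since $\omega(e)=e^{\mc{A}}+e$, the embedding of Proposition \ref{Pro:lower} gives $e(-1)^j\vac=0$ in $V$ for large $j$.

\smallskip
This completes the proof of Theorem \ref{Th:general}, and hence of Theorem \ref{Th:main}.

\begin{proof}[Proof of Corollary \ref{Co:main}]
By Theorem \ref{Th:general}, $X=G.(\cc(\lev)+\overline{\OO}+\p_\ev^\perp)$. The semisimple part of an element of $\lam'+\overline{\OO}+\p_\ev^\perp$, with $\lam'\in\cc(\lev)$, is conjugate to $\lam'$. So the nilpotent elements of $X$ form $G.(\overline{\OO}+\p_\ev^\perp)$, which is the closure of the induced orbit. The generic orbits in $X$ have dimension $\dim\OO+2\dim\n_\ev$, as does the induced orbit. They form a family of dimension $\dim\cc(\lev)$. This proves (1).

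The action map $G\times\Slo_f\to\g_\ev^*$ is smooth, and so is its base change $G\times(X\cap\Slo_f)\to X$. As $X$ is irreducible, (2) follows.
\end{proof}

\end{document}
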